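\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\Eu}{\mathrm{Eu}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Multiplicities in the cycle map]{Multiplicities in the cycle map for
finite W-algebras, and a conjecture of Lusztig}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The simple finite dimensional modules over a finite W-algebra have linearly
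independent cycles on a Springer fibre. We study these cycles. For
$\mathfrak{sl}_n$ we show that their multiplicities can exceed $2^{cn^2}$, and
that the largest multiplicity in the characteristic cycle of the intersection
cohomology sheaf of a Schubert variety is $2^{\Theta(n^2)}$. We then disprove
Lusztig's 1997 conjecture, which would express the latter multiplicities, in all
types, by Euler characteristics of varieties of chains in Springer fibres. We
prove that those Euler characteristics are traces of a microlocal monodromy
operator, and that this operator is not unipotent in type $B_3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\g$ be a complex semisimple Lie algebra with Weyl group $W$, and let
$e\in\g$ be nilpotent. In \cite{D}, Dodd attached to each finite dimensional
module $L$ over the W-algebra $U(\g,e)$, with regular integral central
character, an effective cycle $cc(L)$ on the Springer fibre $\B_e$. He proved
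that $cc$ is a $W$-equivariant embedding of the Grothendieck group into
$H_{top}(\B_e,\Q)$. This was meant as the first step toward a complete
description of the finite dimensional modules. Since then the simple modules have
been classified \cite{LO,BL}, and their dimensions have been computed for
integral central characters \cite{Lo}. Their cycles, however, are not known.

The problem of finding them is closely tied to an older one. Let $X_v$ be a
Schubert variety in the flag variety $\B$, and write the characteristic cycle of
its intersection cohomology sheaf as
\[
CC(\IC_v)=\sum_{w}m_{w,v}\,[T^*_{X_w}\B].
\]
Kazhdan and Lusztig \cite{KL2} asked whether this cycle is always irreducible in
type $A$. Kashiwara and Saito \cite{KS} found a reducible one for
$\mathfrak{sl}_8$, and Williamson \cite{Wi} found one for $\mathfrak{sl}_{12}$
with $w$ and $v$ in the same cell, which is the case relevant to W-algebras. In
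both examples the extra component has multiplicity one. Torsion in intersection
cohomology also forces reducibility \cite{VW}. We do not know of any earlier
result on how fast the multiplicities grow. Our first theorem finds the order of
growth of their logarithms.

\begin{thm}\label{thm:size}
There is a constant $c>0$ such that the following hold for all sufficiently
large $n$.

a) There are a nilpotent $e\in\mathfrak{sl}_n$, a simple finite dimensional
$U(\mathfrak{sl}_n,e)$-module $L$ with trivial central character, and a component
of $\B_e$ whose multiplicity in $cc(L)$ is at least $2^{cn^2}$.

b) For $\mathfrak{sl}_n$ we have $2^{cn^2}\le\max_{w,v}m_{w,v}\le 6^{n^2}$.
\end{thm}

For comparison, $\B_e$ has at most $\sqrt{n!}$ components. So a single
multiplicity can be far larger than the number of components, or the order of
$W$.

One would still like a formula. Lusztig \cite{Lu} constructed a basis of $\Z[W]$
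out of constructible functions on the Steinberg variety. He conjectured
\cite[4.17]{Lu} that it agrees with the basis of \cite{KL2} given by the
irreducible components of that variety. This would express all the $m_{w,v}$
through Kazhdan--Lusztig polynomials and Euler characteristics of varieties of
chains of lines in Springer fibres. Geiss, Leclerc and Schr\"oer \cite{GLS}
formulated the analogous conjecture for semicanonical bases. Deng and Xu
\cite{DX} proved that analogue for the quiver $A_2$, and reduced its type $A$
case to a statement about nearby cycles.

\begin{thm}\label{thm:false}
Lusztig's conjecture is false for $\mathfrak{so}_7$. It is false for every $\g$
having a Levi subalgebra of type $B_3$, and in particular in types $B_n$
$(n\ge3)$ and $F_4$.
\end{thm}

The proof rests on identifying what Lusztig's Euler characteristics do compute.
The number $m_{w,v}$ is the dimension of a space of vanishing cycles, the
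microlocal stalk of $\IC_v$ at $w$. This space carries a monodromy operator $T$.

\begin{thm}\label{thm:trace}
Let $\g$ be arbitrary. Let $f$ be the element of Lusztig's ring which corresponds
to a Schubert constructible complex $\F$. Then the coefficient of Lusztig's basis
element $f_w$ in $f$ is the alternating trace of $T$ on the microlocal stalk of
$\F$ at $w$. Lusztig's conjecture holds for $\g$ if and only if $T$ is unipotent
on all microlocal stalks of all the sheaves $\IC_v$.
\end{thm}

The notions used here are defined in section 5. We do not decide the conjecture
in type $A$, nor the conjecture of \cite{GLS}.

For Theorem \ref{thm:size}, we realize the permutation representation of the
Galois group of a Schubert problem inside microlocal stalks. We then choose a
problem with very many solutions whose permutation representation has few
constituents. The use of the Fourier transform to compute characteristic cycles
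is standard, c.f.\ \cite{EM,Ba}. Theorem \ref{thm:trace} comes from A'Campo's
theorem \cite{AC} on the Lefschetz number of a monodromy. Characteristic cycles
in small rank were computed by Tanisaki \cite{Ta}; in our $B_3$ example it is the
monodromy, and not the multiplicity, that matters.

\section{The Cycle Map}

We work over $\C$. Let $G$ be a connected reductive group with $\g$ as the
semisimple part of its Lie algebra, and fix a Borel subgroup $B$. Let $X_w^\circ$
be the $B$-orbits in $\B$, with closures $X_w$. A \emph{Schubert constructible}
complex is one which is constructible for these orbits.

\subsection{Microlocal multiplicities}

We shall use the following standard facts, c.f.\ \cite{KSch,Br}.

The multiplicity of a conormal variety in the characteristic cycle of a perverse
sheaf is a nonnegative integer, additive in exact sequences. It is unchanged by
smooth pullback and by closed embeddings of the ambient space. It can be computed
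on a slice $S$ transverse to the stratum at a point $x$, where it becomes the
multiplicity of the fibre $T_x^*S$. In particular, the corresponding
multiplicities for the orbits of a parabolic subgroup on a partial flag variety
are among the $m_{w,v}$: one labels each orbit by the longest element of its
double coset.

Now let $E$ be a vector space. The Fourier transform is an exact equivalence
between conic perverse sheaves on $E$ and on $E^*$, and the multiplicity of
$T_0^*E$ is the generic rank of the transform. Let $\mathcal G$ be a smooth
projective variety and $Y\subset\mathcal G\times E$ a subbundle, with annihilator
$Y^\perp\subset\mathcal G\times E^*$. Then the Fourier transform takes the direct
image of $\C_Y$ in $E$ to a shift of the direct image of $\C_{Y^\perp}$ in $E^*$.

\subsection{Comparison with W-algebra modules}

In this subsection $\g=\mathfrak{sl}_n$. Let $\mathbb O$ be the orbit of $e$. Let
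$K$ be the rational Grothendieck group of finite dimensional $U(\g,e)$-modules
with trivial central character, and put $H=H_{top}(\B_e,\Q)$, an irreducible
$W$-module. We need three known results.

\begin{enumerate}
\item The map $cc:K\to H$ is injective and $W$-equivariant
\cite[Theorem 1]{D}. By its construction, $cc(L)$ is a combination of components
with nonnegative integer coefficients.

\item The $W$-module $K$, with its basis of simple modules, is isomorphic to the
module of any one-sided Kazhdan--Lusztig cell attached to $\mathbb O$, with its
Kazhdan--Lusztig basis (\cite[Chapter 8]{BK}, \cite[Theorem 1.4]{KL1}; see also
\cite[\S7]{LO}).

\item Let $Z=\{(x,B',B''): B',B''\in\B_x\}$ be the Steinberg variety. Its
components $Z_w$ are the conormal varieties of the $G$-orbits in $\B\times\B$.
The map $[\IC_v]\mapsto\sum_wm_{w,v}[Z_w]$ is $W\times W$-equivariant
\cite{KT}. The image of the support of this cycle in $\g$ is the closure of the
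orbit attached to the two-sided cell of $v$ \cite{BB}. The classes $[Z_w]$ lying
over $\overline{\mathbb O}$, modulo those lying over its boundary, form the
bimodule $H\otimes H$. Here $[Z_w]$ corresponds to $[C']\otimes[C'']$, where a
generic triple $(e,B',B'')\in Z_w$ has $B'\in C'$ and $B''\in C''$
\cite[\S3.5]{CG}. We then write $Z_w\sim(C',C'')$.
\end{enumerate}

\begin{lem}\label{lem:compare}
Let $v$ lie in the two-sided cell attached to $\mathbb O$. Suppose that
$Z_v\sim(C_0,C_1)$ and $Z_w\sim(C_0,C)$ for components $C_0,C_1,C$ of $\B_e$.
Then there is a simple module $L$ such that the multiplicity of $C$ in $cc(L)$ is
at least $m_{w,v}$.
\end{lem}

\begin{proof}
Let $W$ act through the second factor, and let $M$ be the module of the one-sided
cell of $v$ for this action. Take the characteristic cycle, pass to $H\otimes H$,
and take the coefficient of $[C_0]$ in the first factor. An element strictly
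below $v$ in the one-sided preorder lies in a strictly lower two-sided cell, so
by (3) it is sent to zero. We therefore get a $W$-map $\rho:M\to H$. In $\rho(v)$
the coefficient of $C_1$ is $m_{v,v}=1$, and that of $C$ is $m_{w,v}$.

Identify $M$ with $K$ by (2), and let $L$ correspond to $v$. By (1) and Schur's
lemma, $cc(L)=\kappa\rho(v)$ for a nonzero scalar $\kappa$. This scalar is the
multiplicity of $C_1$ in $cc(L)$, so it is a positive integer.
\end{proof}

\section{Schubert Problems}

\subsection{A slice}\label{ss:slice}

Let $V=V_0\oplus V_1\oplus\dots\oplus V_s$, with $\dim V_j=b_j$, and put
$V_+=V_1\oplus\dots\oplus V_s$. Consider the two partial flags
\[
F_j=V_0\oplus V_1\oplus\dots\oplus V_j,\qquad
F'_j=V_0\oplus V_{j+1}\oplus\dots\oplus V_s\qquad(0\le j\le s).
\]
The first is increasing and the second is decreasing. Let $P$ and $P'$ be their
stabilizers in $GL(V)$. We study the $P$-orbits on the variety of flags of the
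same type as $F'$, and we denote the orbit of $F'$ by $w$.

The space $E=\Hom(V_0,V_+)$ is a complement to $\mathfrak p+\mathfrak p'$ in
$\End(V)$. Hence $z\mapsto F'(z)=(1+z)F'$ embeds $E$ as a slice to the orbit $w$.
Scaling $V_+$ gives a one parameter subgroup of $P\cap P'$ which contracts $E$ to
$0$, so $E$ is transverse to all $P$-orbits. If $z_j:V_0\to V_j$ are the
components of $z$, then
\begin{equation}\label{eq:intrinsic}
F_0\cap F'_s(z)=\ker z,\qquad
F_{j-1}+F'_j(z)=\operatorname{im}z_j\oplus\bigoplus_{i\ne j}V_i\quad(1\le j\le s).
\end{equation}

Choose integers $k_j$ with $0<k_j\le b_j$. Assume that for $j\geq1$ we have
$k_j\le k_0$, $b_j\le b_0$, and $l_j:=b_0-k_0-b_j+k_j>0$. For a subspace
$V_j'\subset V_0$ of dimension $b_j$, the condition $\dim(U\cap V'_j)\ge k_j$
defines a Schubert variety in $\Gr(k_0,V_0)$. Its partition is the rectangle with
$k_j$ rows and $l_j$ columns. Assume that
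\[
\sum_{j\ge1}k_jl_j=k_0(b_0-k_0),
\]
and let $d$ be the intersection number of these $s$ Schubert varieties.

\begin{prop}\label{prop:realize}
If $d>0$, there is a $P$-orbit $v$ with $m_{w,v}\ge d/(k_0+1)^{s+1}$.
\end{prop}

\begin{proof}
Let $\mathcal G=\prod_{j=0}^s\Gr(k_j,V_j)$, and consider the vector bundle
\[
Y=\{(U_0,\dots,U_s,z)\in\mathcal G\times E:\ zU_0=0,\
\operatorname{im}z_j\subset U_j\text{ for }j\ge1\},
\]
with its projection $\pi:Y\to E$.

We first check that $R\pi_*\C_Y$ comes from the flag variety. Let $\mathcal Y$ be
the variety of tuples $(F'',U_0,R_1,\dots,R_s)$. Here $F''$ is a flag of the type
of $F'$, $U_0\subset F_0\cap F''_s$ has dimension $k_0$, and
$R_j\supset F_{j-1}+F''_j$ has codimension $b_j-k_j$ in $V$. The map
$\mathcal Y\to GL(V)/P'$ is proper and $P$-equivariant. By \eqref{eq:intrinsic},
its restriction over $E$ is $\pi$. Since $E$ is transverse to the orbits, every
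composition factor of the perverse cohomology of $R\pi_*\C_Y$ is a composition
factor of the shifted restriction of some $\IC_v$. So it suffices to find such a
composition factor whose Fourier transform has generic rank at least
$d/(k_0+1)^{s+1}$.

Identify $E^*$ with $\Hom(V_+,V_0)$. The fibre of $Y$ over a point of
$\mathcal G$ is $\Hom(V_0/U_0,\bigoplus_{j\ge1}U_j)$, and therefore
\[
Y^\perp=\{(U_0,\dots,U_s,\xi):\ \xi U_j\subset U_0\text{ for }j\ge1\}.
\]
A generic $\xi$ embeds $V_1,\dots,V_s$ as generic subspaces of $V_0$. By
Kleiman's transversality theorem, there are exactly $d$ subspaces $U_0$ with
$\dim(U_0\cap\xi V_j)\ge k_j$ for all $j\geq1$, and for each of them equality
holds for all $j$. Thus $U_0$ determines the other $U_j$, and over a dense open
subset of $E^*$ the map $Y^\perp\to E^*$ is an \'etale cover of degree $d$.

The direct image of the constant sheaf under this cover is a semisimple local
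system $\mathcal L=\bigoplus_i\mathcal L_i^{\oplus a_i}$ of rank $d$, with the
$\mathcal L_i$ simple and distinct. The number $\sum a_i^2=\dim\End\mathcal L$
counts the irreducible components of $Y^\perp\times_{E^*}Y^\perp$ which dominate
$E^*$. Now $Y^\perp\times_{E^*}Y^\perp$ maps to $\mathcal G\times\mathcal G$, and
over each orbit of $\prod_jGL(V_j)$ it is a vector bundle, hence irreducible.
Such an orbit is determined by the $s+1$ dimensions $\dim(U_j\cap U'_j)$. So
\[
\sum_ia_i\le\sum_ia_i^2\le(k_0+1)^{s+1},
\]
and some $\mathcal L_i$ has rank at least $d/(k_0+1)^{s+1}$. The intermediate
extension of this $\mathcal L_i$ is a composition factor of the perverse
cohomology of the direct image of $\C_{Y^\perp}$. Its inverse Fourier transform is
the composition factor we want.
\end{proof}

\subsection{A problem with many solutions}\label{ss:count}

For $m\ge1$ we take
\[
s=100,\qquad b_0=52m,\quad k_0=2m,\qquad b_j=50m,\quad k_j=m\quad(j\ge1).
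\]
Then $l_j=m$, and $\sum k_jl_j=100m^2=\dim\Gr(2m,52m)$.

\begin{lem}\label{lem:count}
For this problem, $d\ge2^{8m^2}$.
\end{lem}

\begin{proof}
Let $R$ be the irreducible representation of $GL_{2m}$ whose highest weight is
the $m\times m$ square. Schubert classes multiply by the Littlewood--Richardson
rule, so $d$ is the multiplicity of $\det^{50m}$ in $R^{\otimes100}$. Write
$R^{\otimes50}=\bigoplus_\lambda R_\lambda^{\oplus c_\lambda}$. As
$R^*\cong R\otimes\det^{-m}$, we have $d=\sum c_\lambda^2$.

Each $\lambda$ which occurs has at most $2m$ rows and $50m$ columns. There are
$\beta=\binom{52m}{2m}$ such partitions, and $\beta\le(26\exp(1))^{2m}<71^{2m}$.
Weyl's formula gives
\[
\dim R_\lambda\le\prod_{1\le i<j\le2m}\Bigl(1+\frac{50m}{j-i}\Bigr)
=\prod_{i=1}^{2m-1}\binom{52m-i}{2m-i}\le\beta^{2m-1},
\]
and also
\[
\dim R=\prod_{i\le m<j\le2m}\Bigl(1+\frac m{j-i}\Bigr)\ge(3/2)^{m^2}.
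\]
By the Cauchy--Schwarz inequality,
\[
(3/2)^{50m^2}\le\sum_\lambda c_\lambda\dim R_\lambda
\le\sqrt d\,\sqrt\beta\,\beta^{2m-1}\le\sqrt d\cdot71^{4m^2}.
\]
Finally, $(3/2)^{50}>6\cdot10^8>16\cdot71^4$, so $\sqrt d\ge16^{m^2}$.
\end{proof}

\section{The Size of the Multiplicities}

\subsection{Passing to a single cell}

The orbits $w$ and $v$ of Proposition \ref{prop:realize} need not lie in the same
cell, so Lemma \ref{lem:compare} does not yet apply. We remedy this by enlarging
$V$.

Choose vector spaces $D_0,\dots,D_{s-1}$ and $D_s=0$ with
$\dim D_{j-1}\ge\dim D_j+b_j$ for $1\le j\le s$. Put $D=\bigoplus D_j$,
$D_{\le j}=D_0\oplus\dots\oplus D_j$, and $\tilde V=V\oplus D$, and let
$n=\dim\tilde V$. Let $\tilde F$ be the flag $\tilde F_j=F_j\oplus D_{\le j}$,
with stabilizer $\tilde P$, and let $\tilde F'$ be the flag
\[
D_{\le0}\subset\dots\subset D_{\le s-1}=D\subset D\oplus F'_s\subset\dots\subset
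D\oplus F'_0=\tilde V.
\]
As in section \ref{ss:slice}, a slice to the $\tilde P$-orbit of $\tilde F'$ is
given by the flags $(1+z+z')\tilde F'$, where $z\in E$ and
\[
z'\in E'=\bigoplus_{j<k}\Hom(D_j,D_k\oplus V_k).
\]
If $u$ is the $P$-orbit of $F'(z)$, let $\tilde u$ be the $\tilde P$-orbit of
$(1+z)\tilde F'$. Orbits are determined by the dimensions of the intersections
with the fixed flag, so $u\mapsto\tilde u$ is well defined and injective.

\begin{lem}\label{lem:cell}
Let $\mathbb O$ be the Richardson orbit of $\tilde P$, and let $e\in\mathbb O$.
For each orbit $v$ meeting $E$ we have $m_{\tilde w,\tilde v}=m_{w,v}$, and the
pair $\tilde w,\tilde v$ satisfies the hypotheses of Lemma \ref{lem:compare}.
\end{lem}

\begin{proof}
We have $z'=0$ if and only if $(1+z+z')D_{\le j}\subset\tilde F_j$ for all $j$.
This condition on a flag is closed and $\tilde P$-invariant. Therefore the
intersection of the orbit $\tilde v$ with the slice $E\oplus E'$ lies in $E$,
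where it equals the intersection of the orbit $v$ with $E$. The same then holds
for the closures, and the multiplicities agree.

Let $\xi\in\End(\tilde V)$ vanish on $V_0\oplus D_0$ and embed $V_j\oplus D_j$
into $D_{j-1}$ for each $j\ge1$. Then $\xi$ lowers every step of $\tilde F$. For
any $z\in E$ it also lowers every step of $(1+z)\tilde F'$, because
$\xi\tilde V\subset D$. So $\xi$ is conormal to each orbit $\tilde u$. Moreover
$\ker\xi^{j+1}=\tilde F_j$ for all $j$. This condition is open, and it
characterizes the elements of $\mathbb O$ in the nilradical of
$\tilde{\mathfrak p}$.

Pass now to full flags. It follows that a generic point $(x,B',B'')$ of
$Z_{\tilde u}$ has $x\in\mathbb O$, and that $B'$ refines the flag of kernels of
the powers of $x$. The full flags which refine the flag of kernels of $e$ form a
component $C_0$ of $\B_e$. Hence both $Z_{\tilde w}$ and $Z_{\tilde v}$ have $C_0$
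as their first component.

Finally, the sheaf on $\B\times\B$ which corresponds to $\IC_{\tilde v}$ is pulled
back from $GL(\tilde V)/\tilde P$ in the first factor. So its characteristic
variety lies over $\overline{\mathbb O}$. It contains $Z_{\tilde v}$, so its image
is all of $\overline{\mathbb O}$. By fact (3) of section 2, $\tilde v$ lies in the
two-sided cell attached to $\mathbb O$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{thm:size}]
Take the data of section \ref{ss:count}. With $\dim D_j=50m(100-j)$ we get $n=am$
for an absolute constant $a$. Any larger $n$ is obtained by enlarging $D_0$.
Given $n$, put $m=\lfloor n/a\rfloor$. By Proposition \ref{prop:realize} and
Lemmas \ref{lem:count} and \ref{lem:cell}, there is a $v$ with
\[
m_{\tilde w,\tilde v}\ge2^{8m^2}(2m+1)^{-101},
\]
and this is at least $2^{m^2}$ when $m$ is large. This gives the lower bound in
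b), and Lemma \ref{lem:compare} gives a).
\end{proof}

\subsection{The upper bound}

Let $G=GL_n$, with $B$ upper triangular, and let $j$ be the inclusion of the open
cell in $\B$. Every $\IC_v$ is a composition factor of the perverse sheaf
$Rj_*\C[\dim\B]$, because every simple module in the principal block of category
$\mathcal O$ occurs in the dominant Verma module. So it suffices to bound the
multiplicities of this one sheaf.

Fix $w$. We work in the affine chart of $\B$ formed by the matrices $g=\dot wy$,
with $y$ lower unitriangular. The complement of the open cell is the zero set of
the product $f$ of the lower left corner minors of $g$. Let $\Gamma$ be the graph
of $d\log f$, a subvariety of the cotangent bundle of the chart, which is an
affine space. By Ginzburg's theorem \cite[Theorem 3.2]{Gi}, the characteristic
cycle we want is the limit of the dilates $t\Gamma$ as $t\to0$. Hence each of its
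multiplicities is at most the degree of $\overline\Gamma$.

On the open cell we can write $bgu=\dot w_0$, with unique $b\in B$ and upper
unitriangular $u$. Then $f(g)^{-1}$ is, up to sign, the value at $b$ of a
character of $B$. Its logarithmic differential is $\tr(h\,db\,b^{-1})$ for a
fixed diagonal matrix $h$. Differentiating $bgu=\dot w_0$ gives
\[
db\,b^{-1}+b\,dg\,u\dot w_0^{-1}+\dot w_0u^{-1}du\,\dot w_0^{-1}=0 .
\]
The last term is strictly lower triangular, so
$d\log f=\tr(hb\,dg\,u\dot w_0^{-1})$.

Thus $\Gamma$ is a linear projection of the variety of quadruples $(g,\xi,b,u)$
defined by the $n^2$ cubic equations $bgu=\dot w_0$, together with fewer than
$n^2$ quadratic equations expressing the covector $\xi$ in terms of $b$ and $u$.
By B\'ezout's inequality, $\deg\overline\Gamma\le3^{n^2}2^{n^2}$. This completes
the proof of Theorem \ref{thm:size}.

\section{Microlocal Monodromy}

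In this section $G$ is again arbitrary.

\subsection{Microlocal stalks}

Choose a point $p\in X_w^\circ$, a slice $S$ transverse to $X_w^\circ$ at $p$,
and a generic conormal vector $\xi$ to $X_w^\circ$ at $p$. Let $\phi$ be a
holomorphic function on $S$ with $\phi(p)=0$ and $d\phi_p=\xi|_S$. For a Schubert
constructible complex $\F$, the microlocal stalk is
\[
\Phi_w(\F)=H^*\bigl(S_\epsilon,\ S_\epsilon\cap\phi^{-1}(\eta);\ \F\bigr),
\]
where $S_\epsilon$ is a small ball around $p$ and $0<|\eta|\ll\epsilon$. Moving
$\eta$ once around the origin gives the natural automorphism $T$. Put
\[
n_w(\F)=\sum_i(-1)^i\dim\Phi^i_w(\F),\qquad
t_w(\F)=\sum_i(-1)^i\tr\bigl(T,\Phi_w^i(\F)\bigr).
\]
Both are additive in distinguished triangles. So they depend only on the function
$\chi(\F)$ given by the Euler characteristics of the stalks of $\F$. The space
$\Phi_w(\IC_v)$ is concentrated in one degree and has dimension $m_{w,v}$. The
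local index formula reads
\begin{equation}\label{eq:index}
\chi(\F)=\sum_wn_w(\F)\,\Eu_w,
\end{equation}
where $\Eu_w$ is the local Euler obstruction of $X_w$; c.f.\ \cite{KSch,Gi}.

\subsection{Lusztig's conjecture}

Constructible functions on the Steinberg variety have a convolution product,
defined by integration against the Euler characteristic:
\[
(f*f')(x,B',B''')=\int_{B''\in\B_x}f(x,B',B'')\,f'(x,B'',B''')\,d\chi .
\]
For a simple reflection $s$, let $f_s$ be the characteristic function of $Z_s$.
This is the set of triples $(x,B',B'')$ such that $B'$ and $B''$ lie in a common
minimal parabolic of type $s$ whose nilradical contains $x$. Lusztig \cite{Lu}
proved that the $f_s$ generate a ring $\mathcal A\cong\Z[W]$. He also proved that
$\mathcal A$ has a unique basis $\{f_w\}$ such that the generic value of $f_w$ is
$1$ on $Z_w$ and $0$ on the other components. So the coefficient of $f_w$ in
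$f\in\mathcal A$ is the generic value of $f$ on $Z_w$.

Restriction to $x=0$ identifies $\mathcal A$ with the convolution ring of
$G$-invariant functions on $\B\times\B$, that is, of $B$-invariant functions on
$\B$. We say that $f$ \emph{corresponds to} $\F$ if $f$ restricts to $\chi(\F)$.
The characteristic cycle identifies the same ring with $H_{top}(Z)$, and takes
$\Eu_w$ to $\pm[Z_w]$ \cite{KT,Gi}. Lusztig's conjecture that the two bases agree
is therefore the statement that $f_w$ restricts to $\Eu_w$ for all $w$. (There is
no freedom of sign, since both functions equal $1$ on $X_w^\circ$.) By
\eqref{eq:index}, it is equivalent to the following:
\begin{equation}\label{eq:conj}
\text{if $f$ corresponds to $\F$, the generic value of $f$ on $Z_w$ is $n_w(\F)$.}
\end{equation}

\subsection{The trace formula}

\begin{proof}[Proof of Theorem \ref{thm:trace}]
We must show that the generic value in \eqref{eq:conj} is $t_w(\F)$. By linearity
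we may take $f=f_{s_1}*\dots*f_{s_r}$. Let $Y$ be the Bott--Samelson variety of
chains $(B_0=B,B_1,\dots,B_r)$ in which $B_{i-1}$ and $B_i$ lie in a common
minimal parabolic $P_i$ of type $s_i$. Let $\pi:Y\to\B$ send a chain to $B_r$.
Then $f$ corresponds to $\F=R\pi_*\C_Y$.

View the conormal vector $\xi$ as a nilpotent element of $\g$. By the definition
of convolution, the generic value of $f$ on $Z_w$ is the Euler characteristic of
\[
Y_\xi=\{y\in\pi^{-1}(p):\ \xi\text{ lies in the nilradical of }\mathfrak p_i
\text{ for all }i\}.
\]
The image of $d\pi_y$ is $\sum_i\mathfrak p_i$ modulo $\mathfrak b_r$, and the
annihilator of $\mathfrak p_i$ is its nilradical. So $Y_\xi$ is the set of
$y\in\pi^{-1}(p)$ at which $\xi\circ d\pi_y=0$.

Since $\pi$ is $B$-equivariant, $Y_S=\pi^{-1}(S)$ is smooth near $\pi^{-1}(p)$,
and $T_yY=T_yY_S+\mathfrak b\cdot y$. The covector $\xi$ vanishes on
$\mathfrak b\cdot p$. Hence $Y_\xi$ is exactly the set of critical points of the
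function $\phi\circ\pi:Y_S\to\C$ which lie in $\pi^{-1}(p)$.

By proper base change, $\Phi_w(\F)$ is the cohomology of $\pi^{-1}(p)$ with
coefficients in the vanishing cycle complex of $\phi\circ\pi$. The stalk of this
complex at $y$ is the cohomology of a small ball modulo the Milnor fibre. We now
apply A'Campo's theorem \cite{AC}: the Lefschetz number of the monodromy on the
Milnor fibre of a function on a complex manifold is $0$ at a critical point,
isolated or not. At a regular point it is of course $1$. Therefore the
alternating trace of the monodromy on the stalk at $y$ is $1$ if $y\in Y_\xi$,
and $0$ otherwise.

Decompose the vanishing cycle complex into generalized eigenspaces for the
monodromy. The Euler characteristic of the cohomology of each summand is the
integral of the Euler characteristics of its stalks. Multiplying by the
eigenvalues and adding, we obtain $t_w(\F)=\chi(Y_\xi)$, as required. In
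particular $t_w$ does not depend on the choices of $p$, $S$, $\xi$ and $\phi$.

It follows that \eqref{eq:conj} holds if and only if $t_w(\IC_v)=n_w(\IC_v)$ for
all $w$ and $v$. This says that the trace of $T$ on $\Phi_w(\IC_v)$ equals the
dimension of that space. By the monodromy theorem the eigenvalues of $T$ are
roots of unity, so this happens exactly when they all equal $1$.
\end{proof}

The theorem gives a sufficient condition for Lusztig's formula to be correct at a
given $w$.

\begin{cor}\label{cor:positive}
Suppose that for generic $\xi$ there is a one parameter subgroup $\gamma$ of the
stabilizer of $p$ in $B$ with $\operatorname{Ad}(\gamma(t))\xi=t\xi$. Then
\eqref{eq:conj} holds at $w$, for every $\F$.
\end{cor}

\begin{proof}
Choose $S$ stable under $\gamma$, with linear action, and choose $\phi$ linear.
Then $\phi$ has weight $\pm1$. The action of the unit circle trivializes the
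Milnor fibration of $\phi$ on an invariant ball, and the sheaves $\IC_v$ are
equivariant. So $T=1$ on every $\Phi_w(\IC_v)$.
\end{proof}

This applies to the orbit $w$ of section \ref{ss:slice}, with $\gamma$ scaling
$V_0$. Thus the entries of the transition matrix between the Kazhdan--Lusztig
basis and Lusztig's basis of $\Z[S_n]$ also reach $2^{cn^2}$ in absolute value.

\section{Application to Lusztig's Conjecture}

We now prove Theorem \ref{thm:false}. Let $\C^7$ have the basis
$v_{\pm1},v_{\pm2},v_{\pm3},v_0$, with the symmetric form whose nonzero values
are $(v_i,v_{-i})=1$ for all $i$, including $i=0$. Put $F_1=\langle v_1\rangle$
and $F_2=\langle v_1,v_2\rangle$, and let $P\subset SO_7$ be the stabilizer of
this flag. In the eight dimensional variety of isotropic flags
$F'_1\subset F'_2$, consider the closed $P$-stable subvariety
\[
X=\{F'_1\perp F_2,\ \ F'_2\perp F_1\}.
\]
Our base point $p$ is the flag $F'_1=\langle v_1\rangle$,
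$F'_2=\langle v_1,v_3\rangle$. Its $P$-orbit is the surface on which $F'_1=F_1$,
$F'_2\perp F_2$ and $F_2'\ne F_2$.

Pull back to the full flag variety. The preimage of this orbit has a dense
$B$-orbit $X_w^\circ$, and the preimage of $X$ is a union of Schubert varieties.
Let $\F$ be the constant sheaf on the latter. The pullback is smooth, so
$\Phi_w(\F)$ can be computed on a slice through $p$ in the partial flag variety.

\subsection{The slice}

Near $p$ we can write $F'_1=\langle u\rangle$ and $F'_2=\langle u,u'\rangle$,
with
\begin{align*}
u&=v_1+x_2v_2+x_3v_3+x_0v_0+y_3v_{-3}+y_2v_{-2}+y_1v_{-1},\\
u'&=v_3+r_2v_2+r_0v_0+bv_{-2}+y_3'v_{-3}+y'_1v_{-1}.
\end{align*}
The three isotropy conditions determine $y_1$, $y'_3$ and $y'_1$, and the other
eight entries are coordinates. The orbit of $p$ is locally the plane with
coordinates $r_2,r_0$. So $S=\{r_2=r_0=0\}$ is a slice, with coordinates
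$x_2,x_3,x_0,y_3,y_2,b$. On $S$ the isotropy conditions read
\[
y'_3=0,\qquad y'_1+y_3+bx_2=0,\qquad 2y_1+2x_2y_2+2x_3y_3+x_0^2=0 .
\]
The equations of $X$ are $y_1=y_2=y'_1=0$. Therefore
\[
X\cap S=\{y_2=0,\quad y_3=-bx_2,\quad x_0^2=2bx_2x_3\}.
\]

\subsection{The monodromy}

Let $\Delta\cong(\Z/2)^2$ be the group of diagonal matrices in $SL_3$ with
entries $\pm1$. Its invariants on $\C^3$ are generated by $t_1^2,t_2^2,t_3^2$ and
$t_1t_2t_3$. Hence the formulas
\[
x_2=t_1^2,\qquad x_3=t_2^2,\qquad b=t_3^2,\qquad x_0=\sqrt2\,t_1t_2t_3,\qquad
y_3=-t_1^2t_3^2
\]
identify $X\cap S$ with $\C^3/\Delta$.

A generic linear function $\phi$ on $S$ pulls back to a $\Delta$-invariant
function
\[
a_1t_1^2+a_2t_2^2+a_3t_3^2+(\text{terms of degree at least }3),
\qquad a_1a_2a_3\ne0.
\]
This function has a nondegenerate critical point at the origin of $\C^3$. The
cohomology of a small ball modulo its Milnor fibre is one dimensional and lies in
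degree $3$; it is dual to the class of a Lefschetz thimble. The group $\Delta$
acts on it by the determinant, hence trivially. The monodromy acts by
$(-1)^3=-1$.

Taking $\Delta$-invariants, we find that $\Phi_w(\F)$ is one dimensional, that it
lies in degree $3$, and that $T=-1$ on it. Thus
\[
n_w(\F)=-1,\qquad t_w(\F)=+1 .
\]
By Theorem \ref{thm:trace}, the generic value on $Z_w$ of the function
corresponding to $\F$ is $+1$, whereas \eqref{eq:conj} requires it to be $-1$. So
the conjecture fails for $\mathfrak{so}_7$.

Finally, suppose that $G$ has a Levi subgroup of type $B_3$. The flag variety of
that subgroup is a smooth Schubert variety in $\B$, and its Schubert cells are
Schubert cells of $\B$. A slice in $\B$ can be chosen to contain our slice $S$,
and a generic conormal vector then restricts to a generic one on $S$. So
extending $\F$ by zero changes neither $\Phi_w(\F)$ nor $T$, and the conjecture
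fails for $G$. This proves Theorem \ref{thm:false}.

\begin{rem}
The variety $\C^3/\Delta$ is singular in codimension two, and it is a rational
homology manifold. No Schubert variety of simply laced type has such a
singularity. By Theorem \ref{thm:trace}, the conjecture in the remaining types is
the question whether $T$ can have an eigenvalue other than $1$ there.
\end{rem}

\end{document}
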